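# The statistical dimension of the bivariate isotonic cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** The statistical dimension of the cone of $n\times n$ arrays that are monotone in both indices was known to lie between multiples of $(\log n)^2$ and $(\log n)^8$. We prove that it is asymptotic to $\kappa(\log n)^{7/2}$ for a constant $\kappa\in(0,\infty)$. We also show that the isotonic least squares fit to pure noise has an explicit deterministic limit shape. These results give the exact logarithmic factor in the adaptive risk bound for the fit, and the null law and minimal power of the likelihood ratio test for a monotone trend. That test turns out to be suboptimal, while a $\chi^2$-type test on a dyadic grid attains the minimax rate.

**Contents.** 1. Introduction. 2. The case of a constant mean. 3. Monotone alternatives. 4. Discussion. Appendix A. Auxiliary results. Appendix B. Proofs.

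## 1. Introduction

Let $Y=\theta+g$ be an $n\times n$ array, where $\theta$ is unknown and $g$ has independent $N(0,1)$ entries. When rows and columns are the levels of two ordered factors, one often assumes that $\theta$ is monotone in each of them. We take this to mean nonincreasing. Such arrays form a closed convex cone $\mathcal M_n$, and we write $\Pi$ for the Euclidean projection onto it. The *statistical dimension* of the cone (Amelunxen, Lotz, McCoy & Tropp, 2014) is
$$\delta_n=E\|\Pi g\|^2 .$$

Two basic tasks depend on this number. The first is estimation. The risk of the least squares estimator $\Pi Y$ at a constant mean equals $\delta_n$, and its risk at piecewise constant means is controlled by $\delta_n$ (Bellec, 2018). The second is testing constancy against a monotone trend. There $\delta_n-1$ is the null mean of the likelihood ratio statistic, and $\delta_n$ enters its separation rate (Wei, Wainwright & Guntuboyina, 2019).

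With one index, the statistical dimension is $1+1/2+\dots+1/n$ (Robertson, Wright & Dykstra, 1988). With three or more it grows polynomially, with a known exponent (Han, Wang, Chatterjee & Samworth, 2019). With two, the best bounds we know of are
$$(\log n)^2\lesssim\delta_n\lesssim(\log n)^8 .$$
The upper bound is due to Chatterjee, Guntuboyina & Sen (2018) and the lower bound to Han et al. (2019). Guntuboyina & Sen (2018, Section 3.2) discuss the unresolved logarithmic factors in this model.

We close the gap by proving $\delta_n\sim\kappa(\log n)^{7/2}$. The exponent has two sources. The lattice splits into about $(\log n)^2$ dyadic rectangles. On a typical one, optimizing the boundary of a level set contributes a factor $(\log n)^{3/4}$, which is then squared.

The factor $(\log n)^{3/4}$ is familiar from up-right matching; see Shor (1986), Rhee & Talagrand (1988), Leighton & Shor (1989) and Coffman & Shor (1991). Those results give orders of magnitude, and we need a limit. Otto, Palmieri & Wagner (2025) obtained a limit of this kind, by a two-scale argument, for curves in a Brownian potential with a quadratic penalty. Appendix A uses ideas from both lines of work, and we claim no priority for them. It proves in full the statements that we need.

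Section 2 contains the main result and its consequence for estimation. Section 3 treats testing. All proofs are in the appendices.

## 2. The case of a constant mean

### 2.1. Lower sets and the least squares fit

A *lower set* of a lattice rectangle is a subset whose indicator is nonincreasing in both indices. For an array $\theta$, write $\theta(U)$ for its sum over $U$, and $\theta^\pm$ for its positive and negative parts. Set $\hat\theta=\Pi g$.

For every lower set $U$ and every function $\Psi$,
$$g(U)\le\hat\theta(U),\qquad \langle g-\hat\theta,\Psi(\hat\theta)\rangle=0. \tag{2.1}$$
Indeed, $\hat\theta+\epsilon1_U$ and $\hat\theta\pm\epsilon\Psi(\hat\theta)$ lie in $\mathcal M_n$ for small $\epsilon>0$. Reversing both indices and changing signs preserves the cone, so
$$\delta_n=2E\|\hat\theta^+\|^2. \tag{2.2}$$

For a lattice rectangle $R$, let $W(R)$ be the maximum of $g(U)$ over the lower sets $U$ of $R$, including the empty set.

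### 2.2. The staircase constant

An *$m$-staircase* in a planar rectangle is a union of at most $m$ subrectangles that share its lower left vertex. With $\xi$ a standard white noise on the plane, define
$$v(m)=E\sup\{\xi(U):U\text{ an $m$-staircase in }[0,1]^2\}.$$
This sequence is nonnegative and nondecreasing. In a rectangle of area $A$, the corresponding expectation is $\sqrt A\,v(m)$. Appendix B.1 establishes its growth.

**Proposition 1.** *There is $c_*\in(0,\infty)$ such that $v(m)\sim c_*(\log m)^{3/4}$ as $m\to\infty$.*

### 2.3. Statistical dimension and limit shape

For $1\le x,y\le n$, set
$$\varphi(x,y)=\frac{c_*\{\log(x\wedge y)\}^{3/4}}{2\sqrt{xy}},\qquad \theta^*(x,y)=\varphi(x,y)-\varphi(n+1-x,\,n+1-y).$$
Our main result, proved in Appendix B.2, is the following.

**Proposition 2.** *As $n\to\infty$,*
$$\delta_n\sim\frac{4c_*^2}{35}(\log n)^{7/2}\qquad\text{and}\qquad E\|\hat\theta-\theta^*\|^2=o(\delta_n).$$

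Thus, at a constant mean, the risk of least squares is almost entirely squared bias.

**Remark 1.** *Let $u\in\mathcal M_n$ be constant on each of $k$ rectangles that partition the lattice. Then, for any mean $\theta$,*
$$E\|\Pi Y-\theta\|^2\le\|u-\theta\|^2+k\,\delta_n .$$

This inequality is checked in Appendix B.3. With Proposition 2, it lowers the exponent $8$ in the adaptive bound of Chatterjee et al. (2018) to $7/2$. Equality holds when $k=1$ and $\theta=u$, so the exponent cannot be lowered further.

## 3. Monotone alternatives

Consider testing $\mathbb H_0$: "$\theta$ is constant", at a fixed level $\alpha\in(0,1)$, against
$$\Theta_n(\rho)=\{\theta\in\mathcal M_n:\|\theta-\bar\theta\|\ge\rho\}.$$
A bar denotes the average of the entries. Let $\Phi$ be the standard normal distribution function and $z_\alpha=\Phi^{-1}(1-\alpha)$.

### 3.1. The likelihood ratio test

This test rejects when $T_n=\|\Pi Y\|^2-n^2\bar Y^2$ exceeds its null $(1-\alpha)$-quantile. For general cones, normal approximations in terms of the exact mean and variance are given by Goldstein, Nourdin & Peccati (2017) and Han, Sen & Shen (2022). The limit shape yields more explicit information here; see Appendix B.4.

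**Proposition 3.** *(i) Under $\mathbb H_0$,*
$$\frac{T_n-\delta_n}{2\sqrt{\delta_n}}=\frac{\langle\theta^*,Y\rangle}{\|\theta^*\|}+o_P(1),$$
*and the leading term on the right is $N(0,1)$.*

*(ii) Fix $s>0$ and let $\rho_n^2=2s\sqrt{\delta_n}$. The infimum of the power over $\Theta_n(\rho_n)$ tends to $\Phi(s-z_\alpha)$. This limit is attained along every sequence in $\mathcal M_n$ with $\|\theta-\bar\theta\|=\rho_n$ and $\|\theta-\bar\theta\|_\infty=O(\rho_n/n)$.*

The last condition covers linear trends. So even against these, the test requires a squared distance of order $(\log n)^{7/4}$.

### 3.2. A $\chi^2$-type test on a dyadic grid

Let $K=\lfloor\log_2n\rfloor$. Let $\mathcal R$ list the rectangles $R_{jk}=[1,2^j]\times[1,2^k]$, $0\le j,k\le K$, together with their images under reversal of both indices. With $h_R=1_R/\sqrt{|R|}$, put
$$S_n=\sum_{R\in\mathcal R}\langle Y-\bar Y,h_R\rangle^2 .$$
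Summing squared, normalized step-function contrasts over a dyadic grid, without decorrelating them, is the construction used by Ducharme & Ledwina (2022) for goodness of fit. Products of such step functions appear in Ćmiel & Ledwina (2024). Our grid is geometric and anchored at two corners. The null law of $S_n$ has no unknown parameter, and Appendix B.5 shows that the resulting test is rate optimal.

**Proposition 4.** *(i) If $\rho_n^2/\log n\to\infty$, the power of the level $\alpha$ test rejecting for large $S_n$ tends to one uniformly over $\Theta_n(\rho_n)$.*

*(ii) If $\rho_n^2/\log n\to0$, the infimum over $\Theta_n(\rho_n)$ of the power of any level $\alpha$ test is at most $\alpha+o(1)$.*

## 4. Discussion

With one index, the likelihood ratio test for a monotone trend is minimax rate optimal (Wei et al., 2019). Propositions 3 and 4 show that with two indices it loses exactly a factor of order $(\log n)^{3/4}$ in squared separation. The proofs indicate why. Averages over dyadic rectangles already retain a fixed fraction of every monotone signal, so fitting the fine shape of the level sets only adds noise.

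We have no closed form for $c_*$, which is expressed in Appendix B.1 through a variational problem. We also give no rate of convergence. In particular, the centering $\delta_n$ in Proposition 3 should not be replaced by its asymptotic equivalent. All results assume Gaussian errors with known variance.

## References

Amelunxen, D., Lotz, M., McCoy, M. B. & Tropp, J. A. (2014). Living on the edge: phase transitions in convex programs with random data. *Inf. Inference* 3, 224–294.

Bellec, P. C. (2018). Sharp oracle inequalities for least squares estimators in shape restricted regression. *Ann. Statist.* 46, 745–780.

Boucheron, S., Lugosi, G. & Massart, P. (2013). *Concentration Inequalities.* Oxford University Press.

Chatterjee, S., Guntuboyina, A. & Sen, B. (2018). On matrix estimation under monotonicity constraints. *Bernoulli* 24, 1072–1100.

Ćmiel, B. & Ledwina, T. (2024). Detecting dependence structure: visualization and inference. arXiv:2410.05858.

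Coffman, E. G. & Shor, P. W. (1991). A simple proof of the $O(\sqrt n\log^{3/4}n)$ upright matching bound. *SIAM J. Discrete Math.* 4, 48–57.

Ducharme, G. R. & Ledwina, T. (2022). A new set of tools for goodness-of-fit validation. arXiv:2209.07295.

Goldstein, L., Nourdin, I. & Peccati, G. (2017). Gaussian phase transitions and conic intrinsic volumes: Steining the Steiner formula. *Ann. Appl. Probab.* 27, 1–47.

Guntuboyina, A. & Sen, B. (2018). Nonparametric shape-restricted regression. *Statist. Sci.* 33, 568–594.

Han, Q., Sen, B. & Shen, Y. (2022). High-dimensional asymptotics of likelihood ratio tests in the Gaussian sequence model under convex constraints. *Ann. Statist.* 50, 376–406.

Han, Q., Wang, T., Chatterjee, S. & Samworth, R. J. (2019). Isotonic regression in general dimensions. *Ann. Statist.* 47, 2440–2471.

Leighton, T. & Shor, P. (1989). Tight bounds for minimax grid matching with applications to the average case analysis of algorithms. *Combinatorica* 9, 161–187.

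Otto, F., Palmieri, M. & Wagner, C. (2025). On minimizing curves in a Brownian potential. Preprint.

Rhee, W. T. & Talagrand, M. (1988). Exact bounds for the stochastic upward matching problem. *Trans. Amer. Math. Soc.* 307, 109–125.

Robertson, T., Wright, F. T. & Dykstra, R. L. (1988). *Order Restricted Statistical Inference.* Wiley.

Shor, P. W. (1986). The average-case analysis of some on-line algorithms for bin packing. *Combinatorica* 6, 179–200.

Wei, Y., Wainwright, M. J. & Guntuboyina, A. (2019). The geometry of hypothesis testing over convex cones. *Ann. Statist.* 47, 994–1024.

## Appendix A. Auxiliary results

Constants $C$ may change from line to line, and subscripts show what they depend on. We use four standard facts about centred Gaussian processes (Boucheron, Lugosi & Massart, 2013).

- **(G1) Concentration.** Suppose that each of $Z_1,\dots,Z_N$ has the form $\sup_t(G_t+c_t)$, with $c_t$ deterministic and $EG_t^2\le\sigma^2$. Then $E\max_i|Z_i-EZ_i|^2\le C\sigma^2\log(2N)$.
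- **(G2) Dudley's bound.** If $N(\epsilon)$ is the covering number for $d(t,t')=\|G_t-G_{t'}\|_{L^2}$, then $E\sup_{d(t,t')\le\sigma}|G_t-G_{t'}|\le C\int_0^\sigma\sqrt{\log 2N(\epsilon)}\,d\epsilon$.
- **(G3) Sudakov–Fernique.** If all increments of $G$ have variance at least that of the corresponding increments of $G'$, then $E\max G\ge E\max G'$.
- **(G4) Poincaré.** For continuously differentiable $F$, $\operatorname{var}F(g)\le E\|\nabla F(g)\|^2$.

### A.1. Polygons and rounding

Let $\mathcal P_M$ be the set of continuous functions on $[0,M]$ that are linear between integers and vanish at both ends. Set $D(h)=\frac12\int h'^2$. Let $X(h)$ be the white noise mass of the signed region between the horizontal axis and the graph of $h$. Then $X(0)=0$ and $E\{X(h)-X(f)\}^2=\|h-f\|_1$.

Write $h^\ell(t)=\ell h(t/\ell)$, so that $D(h^\ell)=\ell D(h)$. Comparing covariances gives the following identities in law, as processes in $h$:
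$$X(f+h)-X(f)\overset d=X(h),\qquad X(\tau h)\overset d=\sqrt\tau\,X(h),\qquad X(h^\ell)\overset d=\ell X(h). \tag{A.1}$$

Below, $L$ is always a large power of $4$. Define
$$\mathcal K_L=\{h\in\mathcal P_L:D(h)\le L(\log L)^{3/2}\},$$
$$a(L)=\frac1LE\max_{\mathcal K_L}(X-D),\qquad a=\limsup_{L\to\infty}\frac{a(L)}{\log L}.$$
Elements of $\mathcal K_L$ have slopes bounded by $L$. Let $[h]\in\mathcal P_L$ be obtained by rounding the values of $h$ at integer points to the nearest integers.

**Lemma 1.** *(i) If $R$ is a $p\times p'$ lattice rectangle and $m=p\wedge p'$, then*
$$v(m)-C\sqrt{\log 2m}\le EW(R)/\sqrt{pp'}\le v(m).$$
*(ii) We have $E\sup_{\mathcal K_L}|X(h)-X([h])|\le CL\sqrt{\log L}$. Moreover, for $h\in\mathcal K_L$, both $|D(h)-D([h])|$ and $\|[h]\|_\infty$ are at most $CL(\log L)^{3/4}$.*

*Proof.* (i) Rescale $R$ to the unit square. Every lower set becomes an $m$-staircase, which gives the upper bound.

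Conversely, rounding down the corners of an $m$-staircase to the lattice gives a lower set and removes area at most $1/p+1/p'\le2/m$. Rounding to a grid of mesh $\eta$ shows that $m$-staircases have $N(\sqrt{2\eta})\le(1+1/\eta)^{2m}$. Now apply (G2) with $\sigma^2=2/m$.

(ii) Polygons in $\mathcal P_L$ bounded by $L^2$ have $N(\epsilon)\le(CL^3/\epsilon^2)^L$ for $\epsilon\le\sqrt L$. Also $\|h-[h]\|_1\le L$, so (G2) gives the first claim. The others follow from $|h'-[h]'|\le1$ and $\|h'\|_1\le\sqrt{2LD(h)}$. $\square$

### A.2. Growth of the penalized maximum

**Lemma 2.** *We have $0<a<\infty$.*

*Proof. Upper bound.* Write $L=2^k$ and $\ell_j=2^{k-j}$. Let $p_j$ interpolate $h$ linearly at the multiples of $\ell_j$. Let $h_j$ interpolate the same values after rounding them to the nearest multiple of $\ell_j$. Thus $p_0=h_0=0$, $p_k=h$ and $h_k=[h]$.

The values of $h_j-h_{j-1}$ at the points $i\ell_j$, $1\le i\le2^j$, have the form $\ell_jb_{ji}$ with $b_{ji}$ an integer. Put $N_j=\sum_i(1+|b_{ji}|)$ and $\bar N_j=N_1+\dots+N_j$. Then $\|h_j-h_{j-1}\|_1\le\ell_j^2\bar N_j$. For a fixed array $(b_{j'i})_{j'\le j}$ and $t\ge 0$, it follows that
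$$\operatorname{pr}\{X(h_j)-X(h_{j-1})>2\ell_j(\bar N_j+t)\}\le e^{-2\bar N_j-2t}.$$
Since $\sum_{b\in\mathbb Z}e^{-2(1+|b|)}<1/4$, the sum of $e^{-2\bar N_j}$ over all $j$ and all arrays is less than one. Hence there is a random variable $\zeta\ge0$ with $E\zeta\le1$ such that, for all $h$,
$$X([h])\le\sum_j2\ell_j(\bar N_j+\zeta)\le4\sum_j\ell_jN_j+2L\zeta .$$

Let $\Delta_j=p_j'-p_{j-1}'$. We have $|b_{ji}|\le|p_j-p_{j-1}|(i\ell_j)/\ell_j+3/2$, and $p_j-p_{j-1}$ vanishes at $i\ell_j$ for even $i$. Therefore
$$4\ell_jN_j\le10L+2\|\Delta_j\|_1\le12L+\tfrac12\|\Delta_j\|_2^2 .$$
The $\Delta_j$ are orthogonal with sum $h'$, so $X([h])-D(h)\le12Lk+2L\zeta$. By Lemma 1(ii), $a(L)\le C\log L$.

*Lower bound.* Write $L=4^k$, and let $I$ range over the $4$-adic subintervals of $[0,L]$ of length at least $4$. Let $T_I$ be the tent supported on $I$ with slopes $\pm1$. For signs $\sigma=(\sigma_I)$, put $h_\sigma=\frac14\sum_I\sigma_IT_I$. Then $D(h_\sigma)=kL/32$, so $h_\sigma\in\mathcal K_L$.

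Consider the comparison process
$$G_\sigma=32^{-1/2}\sum_I|I|\,\zeta_{I,\sigma|I}.$$
Here $\sigma|I$ lists the signs of $I$ and its ancestors, and the $\zeta$'s are independent $N(0,1)$ variables.

Fix $\sigma,\sigma'$, and let $\mathcal I$ be the set of maximal intervals on which their signs differ. We have $\sum_{I'\subseteq I}|I'|^2\le\frac43|I|^2$ and $\int T_I=|I|^2/4$. Consequently,
$$E(G_\sigma-G_{\sigma'})^2\le\frac1{12}\sum_{I\in\mathcal I}|I|^2\le\sum_{I\in\mathcal I}\Big|\int_I(h_\sigma-h_{\sigma'})\Big|\le\|h_\sigma-h_{\sigma'}\|_1 .$$
Choosing the signs greedily from the root gives $E\max G_\sigma\ge kL/\sqrt{32\pi}$. By (G3), $a(L)\ge k\{(32\pi)^{-1/2}-1/32\}$, and the bracket is positive. $\square$

### A.3. Nearly optimal polygons with controlled slopes

**Lemma 3.** *For every $\epsilon\in(0,a)$ there are $L$ and $C_\epsilon$ with the following property. For each integer $r\ge1$ and $M=L^r$, there is a finite set $\mathcal F\subset\mathcal P_M$, with slopes bounded by $C_\epsilon r$, such that*
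$$\log|\mathcal F|\le C_\epsilon M,\qquad E\max_{\mathcal F}(X-D)\ge(a-\epsilon)M\log M .$$

*Proof.* Take $L$ large with $a(L)\ge(a-\epsilon/2)\log L$, and let $\mathcal H=\{[h]:h\in\mathcal K_L\}$. By Lemma 1(ii),
$$E\max_{\mathcal H}(X-D)\ge L\{a(L)-C(\log L)^{3/4}\}.$$
Moreover, $|\mathcal H|\le(5L)^L$, and each $u\in\mathcal H$ has $|u'|\le2L$ and $\|u\|_1\le CL^2(\log L)^{3/4}$.

Start with $\mathcal F_0=\{0\}$. Given $\mathcal F_k$ with $k<r$, cut $[0,M]$ into $L^k$ equal intervals and put $\ell=M/L^{k+1}$. Form $\mathcal F_{k+1}$ by adding to any $f\in\mathcal F_k$, on each interval, a translate of $u^\ell$ for some $u\in\mathcal H$. Then $\log|\mathcal F_k|\le2L^k\log(5L)$. Since $f$ is linear on each interval, the energies $D$ add.

For fixed $f\in\mathcal F_k$, let $Z(f)$ be the largest increase of $X-D$ that these additions can produce. It is a sum of separate maxima over the intervals. By (A.1),
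$$EZ(f)=(M/L)\,E\max_{\mathcal H}(X-D).$$
The variances involved in $Z(f)$ are at most $CM^2L^{-k}(\log L)^{3/4}$. Thus (G1) gives
$$E\max_{f\in\mathcal F_k}|Z(f)-EZ(f)|\le CM(\log L)^{7/8}.$$
Applying this at the maximizer of $X-D$ over $\mathcal F_k$, we obtain
$$E\max_{\mathcal F_{k+1}}(X-D)\ge E\max_{\mathcal F_k}(X-D)+M\{a(L)-C(\log L)^{7/8}\}.$$
If $L$ is large enough, $\mathcal F=\mathcal F_r$ has the required properties. $\square$

### A.4. Two-scale inequalities

Let $\mathcal L_M=\{h\in\mathcal P_M:|h'|\le1\}$ and $\Lambda(h)=\int\sqrt{1-h'^2}$.

**Lemma 4.** *For all $m,M\ge1$ and every finite $\mathcal F\subset\mathcal L_M$,*
$$Mv(2mM)\ge E\max_{\mathcal F}\{\sqrt2X+v(m)\Lambda\}-C\sqrt{M\log(2|\mathcal F|)}, \tag{A.2}$$
$$Mv(mM)\le E\max_{\mathcal L_M}\{\sqrt2X+v(m)\Lambda\}+CM\sqrt{\log(2mM)}. \tag{A.3}$$

*Proof.* To $h\in\mathcal L_M$ associate the decreasing path in $[0,M]^2$ with vertices
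$$(x_i,y_i)=(i+h(i),\,M-i+h(i)),\qquad 0\le i\le M.$$
Let $A(h)$ be the region below it. The change of coordinates has Jacobian $2$, so the process $\xi(A(h))-\xi(A(0))$ has the law of $\sqrt2X(h)$.

The $i$th step is the diagonal of a rectangle $R_i$ of area $1-h'^2$, with $h'$ evaluated on $(i-1,i)$. These rectangles have disjoint interiors. Define
$$Z(h)=\sum_{i=1}^M\Big\{\sup_{U_i}\xi(U_i)-\xi(R_i\cap A(h))\Big\},$$
where $U_i$ ranges over the $m$-staircases in $R_i$. Then $EZ(h)=v(m)\Lambda(h)$, and (G1) applies with $\sigma^2=M$.

The union of the $U_i$ and the rectangles $[0,x_i]\times[0,y_i]$ is a $2mM$-staircase. Maximizing its mass over the $U_i$ gives $\xi(A(h))+Z(h)$. Hence (G1) proves (A.2).

For (A.3), Lemma 1(i) lets us restrict to lower sets $U$ of the lattice of mesh $1/m$ in $[0,M]^2$, at a cost $CM\sqrt{\log(2mM)}$. The boundary of $U$ is a lattice path with $2mM$ steps. Its positions after every $2m$ steps define one of at most $(2m+1)^M$ functions $h\in\mathcal L_M$.

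The shorter side of each $R_i$ has at most $m$ cells, so $U\cap R_i$ is an $m$-staircase. Therefore $\xi(U)\le\xi(A(h))+Z(h)$, and (G1) finishes the proof. $\square$

## Appendix B. Proofs

### B.1. Proof of Proposition 1

Set $b=\frac43\,2^{2/3}a$. We show that $v(m)^{4/3}/\log m\to b$, which gives $c_*=b^{3/4}$.

For $\lambda>0$ and $\tau=(\sqrt2/\lambda)^{2/3}$, (A.1) gives the identity of processes
$$\sqrt2X(\tau u)-\lambda D(\tau u)\overset d=2^{2/3}\lambda^{-1/3}\{X(u)-D(u)\}. \tag{B.1}$$

*Step 1: a first upper bound.* Let $M$ be a large power of $4$, and suppose that $v(m)\le\lambda\le(\log M)^{9/8}$. If $h\in\mathcal L_M$, then $h/\tau\in\mathcal K_M$ and $\Lambda(h)\le M-D(h)$. By (A.3) and (B.1),
$$v(mM)\le\lambda+2^{2/3}\lambda^{-1/3}a(M)+C\sqrt{\log(2mM)}. \tag{B.2}$$
Take $m=1$ and $\lambda=(\log M)^{3/4}$. Lemma 2 and the monotonicity of $v$ show that $v(m)=O\{(\log m)^{3/4}\}$.

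*Step 2: the sharp lower bound.* Fix $\epsilon\in(0,a\wedge1)$, and use the families $\mathcal F$ of Lemma 3. Applying (A.2) to $\mathcal F/(C_\epsilon r)$ with $m=1$ gives $v(2L^r)\ge\sqrt r/C_\epsilon'-C_\epsilon'$. Hence $v(m)\to\infty$.

Now let $m$ be large, and put $\lambda=v(m)$, $r=\lceil\sqrt\lambda\,\rceil$ and $M=L^r$. Let $\tau$ correspond to $(1+\epsilon)\lambda$ in (B.1). The slopes of elements of $\tau\mathcal F$ are $O(\lambda^{-1/6})$, so eventually $\Lambda\ge M-(1+\epsilon)D$ on this family. By (A.2),
$$v(2mM)\ge\lambda+2^{2/3}\{(1+\epsilon)\lambda\}^{-1/3}(a-\epsilon)\log M-C_\epsilon .$$
We have $\lambda^{1/3}=o(\log M)$. Convexity of $t\mapsto t^{4/3}$ therefore gives
$$v(2mM)^{4/3}\ge v(m)^{4/3}+\{b_\epsilon-o(1)\}\log(2M),$$
where $b_\epsilon\to b$ as $\epsilon\to0$.

Iterate the map $m\mapsto2mM$ and sum these inequalities. By Step 1, $\log M=o(\log m)$, so monotonicity extends the conclusion from the iterates to all $m$. Letting $\epsilon\to0$ yields $\liminf v(m)^{4/3}/\log m\ge b$.

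*Step 3: the sharp upper bound.* We now know that $\lambda=v(m)\asymp(\log m)^{3/4}$. Let $M$ be the smallest power of $4$ with $\log M\ge(\log m)^{4/5}$. Then (B.2) applies for large $m$.

The quantity $\lambda^{-1/3}\log M$ has order $(\log m)^{11/20}$. It dominates the error term in (B.2) and is $o(\lambda)$. Consequently,
$$v(mM)^{4/3}\le v(m)^{4/3}+\{b+o(1)\}\log M .$$
Iterating as in Step 2 gives $\limsup v(m)^{4/3}/\log m\le b$. $\square$

### B.2. Proof of Proposition 2

Write $J=\log n$ and $\lambda(x,y)=c_*\{\log(x\wedge y)\}^{3/4}$. Comparison with an integral gives
$$\|\varphi\|^2\sim\frac{c_*^2}4\int_0^J\!\!\int_0^J(u\wedge u')^{3/2}\,du\,du'=\frac{2c_*^2}{35}J^{7/2}. \tag{B.3}$$

*Step 1: a bound for all lower sets.* Fix an integer $q\ge1$. Partition the positive integers by making each $x<q$ a singleton and cutting each range $[q2^k,q2^{k+1})$ into $q$ equal intervals. Products of these intervals, intersected with the lattice, form at most $C_qJ^2$ blocks $B$.

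Let $(x_B,y_B)$ be the smallest point of $B$. The sides of $B$ are at most $x_B$ and $y_B$. Every $(x,y)\in B$ satisfies $x\le(1+1/q)x_B$ and $y\le(1+1/q)y_B$.

Let $U$ be a lower set of the lattice. Call a row or column of $B$ *partial* if $U$ contains some but not all of its points. Let $p_B$ and $p_B'$ count the partial columns and rows, and let $R$ be the $p_B\times p_B'$ rectangle where they meet. Then $U\cap B$ is the disjoint union of a lower set of $R$ and the set $U^0$ formed by the full rows and columns.

There are at most $(n+1)^4$ possible pairs $(U^0,R)$. Let $V_B$ be the maximum of $|g(U^0)+W(R)-EW(R)|$ over them. By (G1),
$$EV_B^2\le C|B|J. \tag{B.4}$$
Lemma 1(i) and the arithmetic–geometric mean inequality give
$$g(U\cap B)\le\frac{v(x_B\wedge y_B)}2\Big(\sqrt{\frac{y_B}{x_B}}\,p_B+\sqrt{\frac{x_B}{y_B}}\,p_B'\Big)+V_B1\{U\cap B\ne\emptyset\}. \tag{B.5}$$

Put $d(x)=\sqrt x-\sqrt{x-1}$, so that $d(x)\ge1/(2\sqrt x)$. A column $x$ whose height in $U$ is $H$ is partial in at most one block, and that block has $y_B\le H$. Its total contribution to the terms with $p_B$ in (B.5) is thus at most
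$$(1+1/q)\,d(x)\,v(x\wedge H)\sqrt H .$$

For $y\le H$ we have $\lambda(x,H)-\lambda(x,y)\le c_*\{\log(H/y)\}^{3/4}$. Moreover,
$$\sum_{y\le H}d(y)=\sqrt H,\qquad\sum_{y\le H}\{\log(H/y)\}^{3/4}d(y)\le\int_0^H\frac{\{\log(H/t)\}^{3/4}}{2\sqrt t}\,dt=C\sqrt H .$$
By Proposition 1, there is therefore a sequence $\gamma_n=o(J^{3/4})$ such that
$$v(x\wedge H)\sqrt H\le\sum_{y\le H}\{\lambda(x,y)+\gamma_n\}d(y)\qquad(1\le x,H\le n).$$

Set $\varphi_n(x,y)=2\{\lambda(x,y)+\gamma_n\}d(x)d(y)$. Summing over the columns, and treating the rows in the same way, we obtain for all lower sets $U$
$$g(U)\le(1+1/q)\,\varphi_n(U)+\sum_BV_B1\{U\cap B\ne\emptyset\}. \tag{B.6}$$
Since $d(x)=1/(2\sqrt x)+O(x^{-3/2})$, we also have $\|\varphi_n-\varphi\|^2=o(J^{7/2})$.

*Step 2: the upper bound.* Apply (B.6) to $U=\{\hat\theta>t\}$ and integrate over $t>0$. By (2.1),
$$\|\hat\theta^+\|^2=\langle g,\hat\theta^+\rangle\le(1+1/q)\langle\varphi_n,\hat\theta^+\rangle+\sum_BV_B\,\hat\theta^+(x_B,y_B).$$

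On the rectangle $(x_B/2,x_B]\times(y_B/2,y_B]$, the array $\hat\theta^+$ is at least $\hat\theta^+(x_B,y_B)$. This rectangle has at least $|B|/4$ points, and each point belongs to at most $C_q$ such rectangles. Hence
$$\sum_B|B|\,\hat\theta^+(x_B,y_B)^2\le C_q\|\hat\theta^+\|^2 .$$
By (B.4), $E\sum_BV_B^2/|B|\le C_qJ^3$. Use the Cauchy–Schwarz inequality and let $q\to\infty$ sufficiently slowly. This gives random variables $\Gamma_n\ge0$ with
$$\|\hat\theta^+\|^2\le\langle\varphi,\hat\theta^+\rangle+\Gamma_n\|\hat\theta^+\|,\qquad E\Gamma_n^2=o(J^{7/2}). \tag{B.7}$$
In particular, $\|\hat\theta^+\|\le\|\varphi\|+\Gamma_n$, and so $E\|\hat\theta^+\|^2\le\{1+o(1)\}\|\varphi\|^2$.

*Step 3: the lower bound.* For $t>0$, let $G(t)=E\max_U\{g(U)-t|U|\}\ge0$, the maximum being over lower sets. By (2.1), this maximum is at most $\sum_{x,y}(\hat\theta(x,y)-t)_+$. Integrating in $t$,
$$E\|\hat\theta^+\|^2\ge2\int_0^\infty G(t)\,dt. \tag{B.8}$$

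Fix small $\epsilon,\eta>0$ and write $t=e^{-T/2}$. Let $I_T$ be the interval of those $u$ for which both $u$ and $T-u$ lie in $[\epsilon J,(1-\epsilon)J]$. For the integers $i_0\le i\le i_1$ with $\eta i\in I_T$, define
$$\lambda_i=c_*\{\eta i\wedge(T-\eta i)\}^{3/4},\qquad x_i=\lfloor e^{\eta i}\rfloor,\qquad y_i=\lfloor\lambda_i^2e^{T-\eta i}/4\rfloor .$$
For large $n$, these points lie in the lattice. Uniformly in $T$ and $i$,
$$x_i/x_{i-1}\to e^\eta,\qquad y_{i-1}/y_i\to e^\eta,\qquad x_iy_i\sim\lambda_i^2/(4t^2).$$

For $i_0<i\le i_1$, let $R_i=(x_{i-1},x_i]\times(y_i,y_{i-1}]$. The logarithm of its shorter side is $\eta i\wedge(T-\eta i)+O(\log J)$. Lemma 1(i) and Proposition 1 give
$$EW(R_i)\sim\lambda_i\sqrt{|R_i|}\sim\lambda_i^2\sinh(\eta/2)/t .$$

Let $U$ be the union of the deterministic rectangles $[1,x_i]\times[1,y_i]$ and a maximizing lower set of each $R_i$. This is a lower set with $Eg(U)=\sum_iEW(R_i)$. Its size satisfies
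$$|U|\le x_{i_0}y_{i_0}+\sum_{i>i_0}(x_i-x_{i-1})y_{i-1},$$
where $t(x_i-x_{i-1})y_{i-1}\sim\lambda_i^2(e^\eta-1)/(4t)$.

Now $\sinh(\eta/2)-(e^\eta-1)/4=\eta/4+O(\eta^2)$. It follows that, uniformly in $T$,
$$tG(t)\ge\frac{1-C\eta}4\,c_*^2\int_{I_T}\{u\wedge(T-u)\}^{3/2}\,du-o(J^{5/2}).$$
If $I_T$ contains fewer than two of the points $\eta i$, this bound holds simply because $G\ge0$.

Insert the bound in (B.8), using $2\,|dt|=t\,dT$ for $0\le T\le2J$. Let $n\to\infty$, and then $\epsilon,\eta\to0$. By (B.3), $E\|\hat\theta^+\|^2\ge\{1-o(1)\}\|\varphi\|^2$. Together with Step 2 and (2.2), this proves the formula for $\delta_n$.

*Step 4: the limit shape.* By (B.7),
$$\|\hat\theta^+-\varphi\|^2\le\|\varphi\|^2-\|\hat\theta^+\|^2+2\Gamma_n\|\hat\theta^+\| .$$
The right side has expectation $o(J^{7/2})$. By symmetry, the same holds for $\hat\theta^-$ and the reversed array $\varphi$. The triangle inequality completes the proof. $\square$

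### B.3. Proof of Remark 1

Bellec (2018) shows that least squares over a closed convex set containing $u$ has risk at most $\|u-\theta\|^2$ plus the statistical dimension of the tangent cone at $u$. Here the tangent cone lies in the product of the isotonic cones of the $k$ rectangles. Statistical dimension is monotone under inclusion and additive over products.

By (2.1) and (2.2), which hold on any rectangle, the statistical dimension of each factor is
$$2E\big(\sup\{\langle g,w\rangle:w\ge0\text{ nonincreasing},\ \|w\|\le1\}\big)^2 .$$
Moving the rectangle to the corner $(1,1)$ and extending $w$ by zero shows that this is at most $\delta_n$. $\square$

### B.4. Proof of Proposition 3

The statistic $T_n$ is unchanged when a constant is added to $Y$, and $\theta^*$ sums to zero. We may therefore assume $\bar\theta=0$. With $F(y)=\|\Pi y\|^2$, we then have $T_n=F(g+\theta)-n^2\bar g^2$, where the last term is $\chi_1^2$.

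(i) Since $\nabla F=2\Pi$, (G4) and Proposition 2 give
$$\operatorname{var}\{F(g)-2\langle\theta^*,g\rangle\}\le4E\|\hat\theta-\theta^*\|^2=o(\delta_n).$$
Proposition 2 also implies $\|\theta^*\|^2\sim\delta_n$, and (i) follows. In particular, the critical value is $\delta_n+2\sqrt{\delta_n}\{z_\alpha+o(1)\}$.

(ii) For $\theta\in\mathcal M_n$,
$$2\langle g,\theta\rangle+\|\theta\|^2\le F(g+\theta)-F(g)\le2\langle\hat\theta,\theta\rangle+\|\theta\|^2. \tag{B.9}$$
For the left inequality, use $F(y)=\max_{w\in\mathcal M_n}\{2\langle y,w\rangle-\|w\|^2\}$ and take $w=\hat\theta+\theta$. For the right one, note that $F$ is the squared distance to the polar cone, which contains $g-\hat\theta$.

Uniformly over $\|\theta\|\ge\rho_n$, the left side of (B.9) is $\{1+o_P(1)\}\|\theta\|^2$. By (i), the infimum of the power is at least $\Phi(s-z_\alpha)-o(1)$.

Next, (2.1) shows that the entries of $\hat\theta^+$ sum to $g(\{\hat\theta>0\})$. By symmetry and Lemma 1(i),
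$$E\|\hat\theta\|_1\le2nv(n)=O(nJ^{3/4}).$$
If $\|\theta\|=\rho_n$ and $\|\theta\|_\infty=O(\rho_n/n)$, it follows that $E|\langle\hat\theta,\theta\rangle|=O(J^{13/8})=o(\sqrt{\delta_n})$. Both sides of (B.9) then equal $2s\sqrt{\delta_n}+o_P(\sqrt{\delta_n})$, and the power tends to $\Phi(s-z_\alpha)$. $\square$

### B.5. Proof of Proposition 4

We use the relations
$$\langle h_{R_{jk}},h_{R_{j'k'}}\rangle=2^{-(|j-j'|+|k-k'|)/2},\qquad\sum_{i\in\mathbb Z}2^{-|i|/2}<6 .$$

(i) Assume $\bar\theta=0$. The components of $S_n$ form a Gaussian vector with mean $\mu_R=\langle\theta,h_R\rangle$ and a covariance matrix $\Sigma$ that does not depend on $\theta$. The Gram matrix of each of the two families of rectangles has norm at most $36$. Hence $\|\Sigma\|\le72$, while $\operatorname{tr}\Sigma\le2(K+1)^2$. Thus
$$ES_n=\operatorname{tr}\Sigma+\|\mu\|^2,\qquad\operatorname{var}S_n\le C(J^2+\|\mu\|^2).$$

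By monotonicity, $\mu_{R_{jk}}^2\ge2^{j+k}\theta^+(2^j,2^k)^2$. The right side bounds the sum of $(\theta^+)^2$ over $[2^j,2^{j+1})\times[2^k,2^{k+1})$, and these sets cover the lattice. The reversed rectangles treat $\theta^-$ in the same way, so $\|\mu\|^2\ge\|\theta\|^2$.

By Chebyshev's inequality, the critical value is at most $\operatorname{tr}\Sigma+C_\alpha J$. A second application of that inequality proves (i).

(ii) We use the second moment method, as Wei et al. (2019) do for one index. Let $k_1,\dots,k_K$ be independent and uniform on $\{1,\dots,K\}$, and put
$$\theta=\beta\sum_{j=1}^Kh_{R_{jk_j}},\qquad\beta^2=2\rho_n^2/K\to0 .$$
Then $\theta\in\mathcal M_n$, $\|\theta\|^2\ge\beta^2K$ and $n^2\bar\theta^2\le C\beta^2$. Hence $\theta\in\Theta_n(\rho_n)$ for large $n$.

Let $\theta'$ be an independent copy of $\theta$. Given $\theta'$, we can write $\langle\theta,\theta'\rangle=\beta^2\sum_jZ_j$, where the $Z_j$ are independent, lie in $[0,6]$ and have means at most $36/K$. Therefore
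$$Ee^{\langle\theta,\theta'\rangle}\le\exp\{6(e^{6\beta^2}-1)\}\to1 .$$
The left side is the second moment, under $\theta=0$, of the likelihood ratio of the mixture. So the mixture and the null law merge in total variation. The average power of any level $\alpha$ test is then at most $\alpha+o(1)$, which proves (ii). $\square$
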